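\documentclass{amsart}
\usepackage{amsmath, amsfonts, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mc}[1]{\mathcal{#1}}
\DeclareMathOperator{\FV}{FV}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\RVol}{RVol}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Ad}{Ad}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title{Isoperimetric Functions for Arithmetic Groups above the Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be an irreducible non-uniform lattice in a semisimple Lie group of real rank $r \geq 2$. We prove that the $k$-dimensional filling function of $\Gamma$ is polynomially bounded for every $k > r$, so that $r$ is the only dimension in which polynomial bounds fail. We also show that the filling function of $\SL_n(\Z)$ in its virtual cohomological dimension is $\simeq m^{Q/(Q-1)}$, where $Q = (n^3-n)/6$. This completes the list of filling functions of $\SL_3(\Z)$.
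\end{abstract}

\maketitle

\section{Introduction}

The filling function $\FV^k_\Gamma(m)$ of a group $\Gamma$ measures the volume needed to fill a $(k-1)$-cycle of volume $m$ by a $k$-chain. These functions are higher-dimensional analogues of the Dehn function, and much of their theory grew out of the study of $\SL_n(\Z)$. Bridson and Vogtmann \cite{BV} asked for the higher-dimensional isoperimetric functions of $\GL_n(\Z)$. The same question can be asked of any lattice.

Let $G$ be a connected semisimple Lie group with trivial centre, no compact factors and real rank $r \geq 2$, and let $\Gamma$ be an irreducible non-uniform lattice in $G$. Leuzinger and Young \cite{LY} proved that $\FV^k_\Gamma(m) \simeq m^{k/(k-1)}$ for $2 \leq k < r$ and that $\FV^r_\Gamma(m) \succeq \exp(m^{1/(r-1)})$. Earlier cases of the lower bound include $\SL_n(\Z)$ \cite{ECHLPT} and the case $r=2$ \cite{LP}. For $k > r$, the best general upper bound of which we are aware is Gromov's exponential one \cite{Gro93}. We show that the exponential behaviour does not persist in these dimensions.

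\begin{thm} \label{thm1}
If $k > r$ then $\FV^k_\Gamma$ is bounded above by a polynomial.
\end{thm}

Thus, for $k \geq 2$, the function $\FV^k_\Gamma$ is polynomially bounded if and only if $k \neq r$. The proof also shows that the lower bound quoted above for $k=r$ is exact.

The group $\SL_n(\Z)$ has rank $n-1$ and virtual cohomological dimension $\nu = n(n-1)/2$, and its filling functions are linear for $k > \nu$. In dimension $\nu$ we find the precise exponent.

\begin{thm} \label{thm2}
Let $n \geq 3$ and $Q = (n^3-n)/6$. Then $\FV^\nu_{\SL_n(\Z)}(m) \simeq m^{Q/(Q-1)}$.
\end{thm}

This is the top-dimensional isoperimetric exponent of the subgroup of unitriangular matrices, and the substance of the theorem is the upper bound. For $n=3$ the Bridson--Vogtmann question now has a complete answer: $\FV^2$ is exponential, $\FV^3(m) \simeq m^{4/3}$, and all higher filling functions are linear.

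For $n \geq 4$ we do not determine the exponents in the range $n-1 < k < \nu$. We do show that they can be much larger than the Euclidean exponent $k/(k-1)$.

\begin{thm} \label{thm3}
If $2 \leq a \leq n/2$ then $\FV^{a(n-a)}_{\SL_n(\Z)}(m) \succeq m^p$ for every $p < a/(a-1)$.
\end{thm}

The proof of Theorem~\ref{thm1} adapts the method used by Dison \cite{Dison} for Bestvina-Brady groups. One fills in a non-positively curved ambient space, controlling both the size of the filling and how far it penetrates. One then multiplies its size by the cost of bringing a piece back from that depth. In Dison's setting the depth is linear and the cost quadratic. Here the cost is exponential, but above the rank the depth turns out to be logarithmic. A logarithmic depth was played against an exponential cost by Gersten and Short \cite{GS} for subgroups of hyperbolic groups. Leuzinger and Young \cite{LY} did the same below the rank, using random flats to control the depth.

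Theorem~\ref{thm2} needs a further ingredient. In the top dimension fillings are unique, and we estimate them by counting unimodular bases of $\Z^n$. This leads to an incidence theorem for complete flags in $\R^n$, which for $n=3$ is a form of the Szemer\'edi--Trotter theorem \cite{ST}. We prove it with the polynomial partitions of Guth and Katz \cite{GK}. A link between planar incidences and isoperimetry in the Heisenberg group was found earlier by F\"assler, Orponen and Pinamonti \cite{FOP}.

Section~2 sets up filling functions, volume-radius pairs and relational volume functions. Section~3 contains a general bound on the radius of a minimal filling, from which we deduce Theorem~\ref{thm1} in Section~4. The incidence theorem is proved in Section~5 and applied in Section~6 to obtain the upper bound in Theorem~\ref{thm2}. Section~7 constructs the cycles which give the lower bound in Theorem~\ref{thm2} and prove Theorem~\ref{thm3}.

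\section{Filling Functions}

This section fixes notation and isolates the form of Dison's argument that we need. All chains have integer coefficients, and $k \geq 2$.

\subsection{Volume Functions}

If $c$ is a simplicial chain, write $\|c\|$ for the sum of the absolute values of its coefficients. In a subset of a Riemannian manifold we work instead with Lipschitz singular chains. We write $\mass c$ for the sum of the volumes of the simplices of such a chain, weighted by the absolute values of their coefficients.

\begin{defn}
Let $z$ be a $(k-1)$-cycle in a contractible simplicial complex $Y$. A \emph{filling} of $z$ is a $k$-chain $c$ with $\partial c = z$. Define $\Fill_Y(z)$ to be the infimum of $\|c\|$ over all fillings, and set
\[ \FV^k_Y(m) = \sup \{ \Fill_Y(z) \, : \, \|z\| \leq m \}. \]
For a contractible subset of a Riemannian manifold, make the same definitions with mass in place of the norm.
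\end{defn}

As usual, $f \preceq g$ means that $f(m) \leq Cg(Cm+C) + Cm + C$ for some constant $C$, and $f \simeq g$ means that $f \preceq g \preceq f$. Suppose that a group $\Gamma$ acts properly and cocompactly on a contractible simplicial complex $Y$, or by isometries on a contractible Riemannian manifold with corners $Y$. Then the $\simeq$-class of $\FV^k_Y$ depends only on the quasi-isometry type of $\Gamma$ (see \cite{ECHLPT, Young, LY}), and is written $\FV^k_\Gamma$. In particular we need not distinguish between $\GL_n(\Z)$, $\SL_n(\Z)$ and $\mathrm{PSL}_n(\Z)$.

The homotopical Dehn function $\delta^{k-1}_\Gamma$, defined using spheres and balls, satisfies $\delta^{k-1}_\Gamma \preceq \FV^k_\Gamma$ for $k \geq 3$ (see \cite{ABDY}). The cycles which give our lower bounds are all spheres. Hence the three theorems of the introduction also hold with $\delta^{k-1}$ in place of $\FV^k$.

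\subsection{Volume-Radius Pairs}

Let $X$ be a contractible Riemannian manifold.

\begin{defn}
A pair of functions $(V,R)$ is a \emph{volume-radius pair} for $X$ in dimension $k$ if every $(k-1)$-cycle $z$ of mass at most $m$ has a filling of mass at most $V(m)$ which lies within distance $R(m)$ of the support of $z$.
\end{defn}

\subsection{Passing to a Retract}

Let $\rho : X \rightarrow X_0$ be a locally Lipschitz retraction onto a closed subset. The following definition is modelled on the relational area function of \cite{Dison}, with distance from $X_0$ in the role of the index of a relator.

\begin{defn}
The \emph{relational volume function} $\RVol_k(t)$ of $\rho$ is the least number $\lambda \in [0,\infty]$ such that $\mass \rho_\# c \leq \lambda \mass c$ for every $k$-chain $c$ lying within distance $t$ of $X_0$.
\end{defn}

\begin{prop} \label{prop:push}
If $(V,R)$ is a volume-radius pair for $X$ in dimension $k$ then
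\[ \FV^k_{X_0}(m) \leq V(m) \RVol_k(R(m)). \]
\end{prop}

\begin{proof}
Given a cycle $z$ in $X_0$ of mass at most $m$, let $c$ be a filling supplied by the pair $(V,R)$. It lies within distance $R(m)$ of $X_0$, and $\rho_\# c$ is a filling of $\rho_\# z = z$ in $X_0$.
\end{proof}

\section{The Radius of a Minimal Filling}

In this section we show that an isoperimetric inequality confines minimal fillings to a neighbourhood of their boundaries. The argument is a simplicial version of Gromov's estimate of the filling radius in \cite{Gro83}. Distances between vertices are measured in the $1$-skeleton.

\begin{thm} \label{thm:radius}
Let $Y$ be a contractible simplicial complex in which every $(k-1)$-cycle $z$ satisfies $\Fill_Y(z) \leq C\|z\|^p$. Let $c$ be a filling of $z$ of least norm. Then there is a constant $C'$, depending only on $C$ and $k$, such that every simplex of $c$ lies within the following distance of the support of $z$:
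\begin{enumerate}
\item $C' \log(\|z\|+2)$, if $p=1$;
\item $C' (\|z\|+1)^{1/(k-1)}$, if $p = k/(k-1)$.
\end{enumerate}
\end{thm}

\begin{proof}
Define the \emph{level} of a $k$-simplex to be the least distance from one of its vertices to the support of $z$. For an integer $t \geq 0$, let $c_t$ be the part of $c$ carried by simplices of level at least $t$, and put $v_t = \|c_t\|$.

Let $t \geq 1$ and let $\sigma$ be a simplex occurring in $\partial c_t$. All vertices of $\sigma$ are at distance at least $t$ from the support of $z$. So $\sigma$ does not occur in $z$, and every $k$-simplex containing $\sigma$ has level at least $t-1$. The coefficient of $\sigma$ in $\partial c_{t-1}$ is therefore zero. It follows that
\[ \|\partial c_t\| \leq \|\partial(c_{t-1} - c_t)\| \leq (k+1)(v_{t-1} - v_t). \]

Since $\|c\| = \|c - c_t\| + \|c_t\|$ and $c$ has least norm, $c_t$ is a filling of $\partial c_t$ of least norm. Hence $v_t \leq C\|\partial c_t\|^p$. Combining the two estimates, we obtain a constant $\epsilon \in (0,1]$ such that
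\begin{equation} \label{eq:rec}
v_{t-1} \geq v_t + \epsilon v_t^{1/p} \qquad \text{for all $t \geq 1$.}
\end{equation}

If $p=1$ then \eqref{eq:rec} gives $v_t \leq (1+\epsilon)^{-t} C\|z\|$. As $v_t$ is an integer, it vanishes once the right-hand side is less than $1$. This proves (i).

If $p = k/(k-1)$ and $v_t \neq 0$ then $x = \epsilon v_t^{-1/k}$ lies in $[0,1]$, so that $(1+x)^{1/k} \geq 1 + x/(2k)$. Thus \eqref{eq:rec} gives $v_{t-1}^{1/k} \geq v_t^{1/k} + \epsilon/(2k)$. Since $v_0^{1/k} \leq C^{1/k}\|z\|^{1/(k-1)}$, this proves (ii).
\end{proof}

\section{Proof of Theorem \ref{thm1}} \label{sec:thm1}

Let $X$ be the symmetric space of $G$. We use three known results. From now on $C$ denotes a positive constant, depending on the groups and dimensions involved, whose value may change from line to line.

The first result concerns fillings in $X$. Every Lipschitz $(k-1)$-cycle $z$ in $X$ satisfies
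\begin{align}
\Fill_X(z) &\leq C (\mass z)^{k/(k-1)}, \label{eq:euc} \\
\Fill_X(z) &\leq C \mass z \qquad \text{if $k > r$.} \label{eq:lin}
\end{align}
For \eqref{eq:euc} see \cite{Gro83, Wenger}, and for \eqref{eq:lin} see \cite{Leu14} or \cite{Isl}.

The second is the Federer--Fleming deformation theorem \cite[Theorem~10.3.3]{ECHLPT}. Fix a smooth triangulation $Y$ of $X$ which is invariant under a torsion-free uniform lattice; such lattices exist by \cite{Borel}. Every Lipschitz cycle $z$ can then be written as $z = z' + \partial b$ with $z'$ simplicial, in such a way that $\|z'\|$ and $\mass b$ are at most $C \mass z$ and both $z'$ and $b$ lie within distance $C$ of the support of $z$. Moreover, every Lipschitz chain $c$ with simplicial boundary has the same boundary as a simplicial chain of norm at most $C \mass c$.

The third comes from reduction theory. It is due to Leuzinger \cite{Leu95, Leu04}, and we quote it in the form used in \cite[Section~1]{LY}. There is a contractible $\Gamma$-invariant submanifold with corners $X_0 \subseteq X$, with $\Gamma \backslash X_0$ compact, and a retraction $\rho : X \rightarrow X_0$ whose restriction to the $t$-neighbourhood of $X_0$ is $e^{C(t+1)}$-Lipschitz for every $t \geq 0$. Thus $\FV^k_\Gamma \simeq \FV^k_{X_0}$ and
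\begin{equation} \label{eq:rvol}
\RVol_k(t) \leq e^{Ck(t+1)}.
\end{equation}

\begin{lem} \label{lem:pairs}
The space $X$ has the following volume-radius pairs in dimension $k$:
\begin{enumerate}
\item $\big(Cm, \; C\log(m+2)\big)$, if $k > r$;
\item $\big(C(m+1)^{k/(k-1)}, \; C(m+1)^{1/(k-1)}\big)$, for every $k$.
\end{enumerate}
\end{lem}

\begin{proof}
By the deformation theorem, \eqref{eq:euc} and \eqref{eq:lin} hold for simplicial cycles and fillings in $Y$. Given a Lipschitz cycle $z$ of mass at most $m$, write $z = z' + \partial b$ as above and let $c$ be a simplicial filling of $z'$ of least norm. Then $c+b$ fills $z$. Its mass is bounded by \eqref{eq:lin} in case (i) and by \eqref{eq:euc} in case (ii). The simplices of $Y$ have bounded diameter, so the distance of $c+b$ from the support of $z$ is bounded by the corresponding case of Theorem~\ref{thm:radius}.
\end{proof}

Let $k > r$. Proposition~\ref{prop:push}, Lemma~\ref{lem:pairs}(i) and \eqref{eq:rvol} give
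\[ \FV^k_{X_0}(m) \leq Cm \cdot e^{C \log(m+2)} = Cm(m+2)^{C}, \]
which proves Theorem~\ref{thm1}. Using Lemma~\ref{lem:pairs}(ii) with $k=r$, the same calculation gives $\FV^r_\Gamma(m) \preceq \exp(m^{1/(r-1)})$, matching the lower bound of \cite{LY}.

\section{An Incidence Theorem for Flags}

A \emph{flag} in an $n$-dimensional real vector space is a chain of subspaces $V_1 \subset \cdots \subset V_{n-1}$ with $\dim V_i = i$. We write $V_n$ for the whole space. Thinking projectively, we call $V_1$ the \emph{point} of the flag and $V_2$ its \emph{line}. For $1 \leq i \leq n-1$, an \emph{$i$-panel} is the set of all flags which agree with a given flag except possibly in the subspace $V_i$.

\begin{defn}
A finite non-empty set $\mc{E}$ of flags is \emph{$L$-thick} if every panel which meets $\mc{E}$ contains at least $L$ flags of $\mc{E}$.
\end{defn}

Note that an $L$-thick set $\mc{E}$ meets at most $|\mc{E}|/L$ panels of each type. Note also that the flags of $\mc{E}$ with a given point $V_1$ form an $L$-thick set of flags in $V_n/V_1$. Put
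\[ Q_n = \frac{n^3-n}{6} = \sum_{j=2}^n \binom{j}{2} = \sum_{1 \leq i < j \leq n} (j-i). \]

\begin{thm} \label{thm:flags}
For each $n \geq 2$ there is a constant $c_n > 0$ such that every $L$-thick set of flags in $\R^n$ has at least $c_n L^{\binom{n}{2}}$ distinct points and at least $c_n L^{Q_n}$ elements.
\end{thm}

The proof follows the pattern of the proof of the Szemer\'edi--Trotter theorem by polynomial partitioning (see \cite{KMS}). It uses the following result \cite[Theorem~4.1]{GK}. Given $P$ points in $\R^d$ and an integer $D \geq 1$, there is a non-zero polynomial of degree at most $D$ such that each connected component of the complement of its zero set contains at most $C_d P/D^d$ of the points. We call these components \emph{cells}. We also need two elementary lemmas.

\begin{lem} \label{lem:prune}
Let $E$ be a finite non-empty set and let $\mc{B}$ be a family of sets, at most $B$ of which meet $E$. Then there is a non-empty subset $E' \subseteq E$ such that every member of $\mc{B}$ which meets $E'$ contains at least $|E|/B$ elements of $E'$.
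\end{lem}

\begin{proof}
As long as some member of $\mc{B}$ contains at least one but fewer than $|E|/B$ of the remaining elements, delete those elements. No member is used twice, so fewer than $|E|$ elements are deleted in all.
\end{proof}

In particular, if $\mc{E}$ is an $L$-thick set of flags in $\R^n$ then every subset with at least $|\mc{E}|/3$ elements contains an $L/(3n)$-thick set.

\begin{lem} \label{lem:vanish}
A homogeneous polynomial of degree less than $L$ which vanishes on the point of every flag in an $L$-thick set is zero.
\end{lem}

\begin{proof}
Suppose that the polynomial vanishes on the subspace $V_i$ of every flag in the set. The $i$-panel of such a flag supplies at least $L$ distinct hyperplanes of $V_{i+1}$ on which the polynomial vanishes. Its degree is less than $L$, so it vanishes on $V_{i+1}$. By induction it vanishes on $V_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flags}]
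We use induction on $n$. The case $n=2$ is immediate. Let $n \geq 3$, let $\mc{E}$ be $L$-thick and let $P$ be the number of its points. Each point lies in at least $c_{n-1}L^{Q_{n-1}}$ flags of $\mc{E}$, and $Q_n = Q_{n-1} + \binom{n}{2}$. So it suffices to prove the bound on $P$. We may assume that $L \geq 4n$.

Choose an affine chart $\R^{n-1}$ of projective space which contains all $P$ points. Take a polynomial partition of these points with $D = \lfloor L/(4n) \rfloor$, and let $Z$ be the zero set of the polynomial. Divide $\mc{E}$ into three parts:
\begin{enumerate}
\item $\mc{E}_1$ consists of the flags whose point lies in $Z$;
\item $\mc{E}_2$ consists of the flags whose point lies in a cell which contains the point of no other flag of $\mc{E}$ from the same $1$-panel;
\item $\mc{E}_3$ consists of the remaining flags.
\end{enumerate}

Since $D < L/(3n)$, Lemma~\ref{lem:vanish} applied to the homogenised polynomial shows that $\mc{E}_1$ contains no $L/(3n)$-thick set. Hence $|\mc{E}_1| < |\mc{E}|/3$.

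The flags in a $1$-panel share a line. If one of them lies in $\mc{E}_2$ then this line is not contained in $Z$, and so it meets at most $D+1$ cells. Thus each $1$-panel contains at most $D+1$ flags of $\mc{E}_2$, and $|\mc{E}_2| \leq (D+1)|\mc{E}|/L \leq |\mc{E}|/3$.

It follows that $|\mc{E}_3| \geq |\mc{E}|/3$, so $\mc{E}_3$ contains an $L/(3n)$-thick set $\mc{E}'$. Fix a point $x$ of $\mc{E}'$. By the inductive hypothesis in $\R^n/x$, the flags of $\mc{E}'$ with point $x$ have at least $c_{n-1}(L/3n)^{\binom{n-1}{2}}$ distinct lines. By the definition of $\mc{E}_3$, each of these lines contains a point of $\mc{E}$ which differs from $x$ and lies in the same cell as $x$. Distinct lines through $x$ give distinct points, and therefore
\[ \frac{C P}{D^{n-1}} \geq c_{n-1} \left( \frac{L}{3n} \right)^{\binom{n-1}{2}}. \]
As $D \geq L/(8n)$ and $\binom{n-1}{2} + n-1 = \binom{n}{2}$, this is the required bound.
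\end{proof}

\section{The Upper Bound in Theorem \ref{thm2}}

In this section $\Gamma = \SL_n(\Z)$ with $n \geq 3$, and $Q = Q_n$. By \cite{Ash}, $\Gamma$ acts properly and cocompactly on a contractible simplicial complex $W$ of dimension $\nu$, a triangulation of the well-rounded retract. In particular $\FV^k_\Gamma$ is linear for $k > \nu$. We will show that every $\nu$-chain $c$ in $W$ satisfies
\begin{equation} \label{eq:top}
\|c\| \leq C \|\partial c\|^{Q/(Q-1)}.
\end{equation}

\begin{defn}
A \emph{frame} is an unordered decomposition of $\Z^n$ as a direct sum of $n$ subgroups of rank one. A \emph{block} is an unordered decomposition of $\Z^n$ as a direct sum of one subgroup $\Pi$ of rank two and $n-2$ subgroups of rank one. A frame \emph{belongs} to a block if it is obtained from the block by splitting $\Pi$. A \emph{triangle} of a block is a triple of its frames, given by the splittings
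\[ \langle u \rangle \oplus \langle v \rangle, \qquad \langle u \rangle \oplus \langle u+v \rangle, \qquad \langle u+v \rangle \oplus \langle v \rangle \]
for some basis $u,v$ of $\Pi$.
\end{defn}

The frames and triangles of a block are the edges and triangles of the Farey tessellation, whose vertices are the rank one summands of $\Pi$. Each triangle determines its block, and each frame lies in finitely many triangles. The group $\Gamma$ acts transitively on frames, with finite stabilisers.

\begin{lem} \label{lem:frames}
A finite set $\mc{F}$ of frames which meets at most $B$ blocks satisfies $|\mc{F}| \leq C B^{Q/(Q-1)}$.
\end{lem}

\begin{proof}
Assume that $\mc{F}$ is non-empty and put $L = |\mc{F}|/B$. By Lemma~\ref{lem:prune} there is a non-empty subset $\mc{F}' \subseteq \mc{F}$ such that every block which meets $\mc{F}'$ contains at least $L$ of its frames. An ordering $\ell_1, \ldots, \ell_n$ of a frame defines a flag in $\R^n$, with $V_i$ the span of $\ell_1, \ldots, \ell_i$. Let $\mc{E}$ be the set of flags arising from all orderings of all frames in $\mc{F}'$.

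We claim that $\mc{E}$ is $L/2$-thick. Fix an ordered frame from $\mc{F}'$ and an index $i$. Consider the block to which this frame belongs with $\Pi = \ell_i \oplus \ell_{i+1}$. It contains at least $L$ frames of $\mc{F}'$. These form a set of non-crossing chords of a circle, and so have at least $L/2$ distinct endpoints $\ell \subset \Pi$. For each endpoint, order a frame containing it so that $\ell$ is in position $i$ and the summands outside $\Pi$ keep their positions. The resulting flags of $\mc{E}$ are distinct and lie in the $i$-panel of the original flag. This proves the claim.

Theorem~\ref{thm:flags} now gives
\[ n! \, |\mc{F}| \geq |\mc{E}| \geq c_n \left( \frac{|\mc{F}|}{2B} \right)^Q, \]
and the lemma follows on rearranging.
\end{proof}

To relate frames to chains we use the Steinberg module $\St$, the top reduced homology group of the Tits building of $\mathbb{Q}^n$. Write $C^j_c$ for the group of finitely supported simplicial $j$-cochains on $W$, and $\delta$ for the coboundary map. By Borel--Serre duality \cite[\S 11.4]{BS} there are isomorphisms of $\Gamma$-modules
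\[ C^\nu_c / \delta C^{\nu-1}_c = H^\nu_c(W) \cong H^\nu(\Gamma; \Z\Gamma) \cong \St. \]
A frame $F$ determines an apartment class $[F] \in \St$, well defined up to sign, and $\gamma[F] = \pm[\gamma F]$ for $\gamma \in \Gamma$. Ash and Rudolph \cite{AR} proved that the classes of frames generate $\St$. They also showed that, for a suitable choice of signs,
\begin{equation} \label{eq:three}
[F] \pm [F'] \pm [F''] = 0
\end{equation}
whenever $\{F,F',F''\}$ is a triangle.

\begin{lem} \label{lem:transfer}
Let $c$ be a $\nu$-chain in $W$ and let $m = \|\partial c\|$. There exist a finitely supported function $\phi$ from frames to non-negative integers, and a non-negative function $\epsilon$ on triangles, such that:
\begin{enumerate}
\item $\|c\| \leq C \sum_F \phi(F) + Cm$;
\item $\sum_\tau \epsilon(\tau) \leq Cm$;
\item $\phi(F) \leq \phi(F') + \phi(F'') + \epsilon(\tau)$ for every triangle $\tau$ and every ordering $F,F',F''$ of its frames.
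\end{enumerate}
\end{lem}

\begin{proof}
The stabilisers of simplices of $W$ have bounded order. So for each $b \in C^{\nu-1}_c$ there is a constant $C_b$, independent of $c$, with
\begin{equation} \label{eq:cob}
\sum_{\gamma \in \Gamma} |\langle \gamma \, \delta b, c \rangle| = \sum_{\gamma \in \Gamma} |\langle \gamma b, \partial c \rangle| \leq C_b m.
\end{equation}
All of the cochains chosen below are independent of $c$.

Fix a frame $F_0$ and a cochain $\zeta \in C^\nu_c$ representing $[F_0]$. Define
\[ f(\gamma) = \langle \gamma \zeta, c \rangle, \qquad \phi(F) = \max \{ |f(\gamma)| \, : \, \gamma F_0 = F \}. \]
These functions have finite support because the action is proper. Since the stabiliser of $F_0$ is finite, $\sum_\gamma |f(\gamma)| \leq C \sum_F \phi(F)$.

Let $\sigma$ be an oriented $\nu$-simplex and let $\sigma^*$ be the dual cochain. The classes of frames generate $\St$, so we can write $\sigma^* = \sum_{i=1}^l \pm \gamma_i \zeta + \delta b$ for some $\gamma_i \in \Gamma$ and $b \in C^{\nu-1}_c$. By \eqref{eq:cob},
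\[ \sum_{\gamma} |\langle \gamma\sigma^*, c \rangle| \leq l \sum_\gamma |f(\gamma)| + C_b m. \]
Summing over representatives $\sigma$ of the finitely many orbits of $\nu$-simplices gives (i).

Let $\tau_1, \ldots, \tau_s$ be the triangles containing $F_0$, and write $\tau_j = \{F_0, \gamma_j' F_0, \gamma_j'' F_0\}$. By \eqref{eq:three} there are cochains $b_j \in C^{\nu-1}_c$ with
\[ \zeta \pm \gamma_j' \zeta \pm \gamma_j'' \zeta = \delta b_j. \]
Define $\epsilon(\tau)$ to be the sum of $|\langle \gamma \, \delta b_j, c \rangle|$ over all pairs $(\gamma, j)$ with $\gamma\tau_j = \tau$. Then (ii) follows from \eqref{eq:cob}.

Finally, let $\tau = \{F,F',F''\}$ and choose $\gamma$ with $\gamma F_0 = F$ and $|f(\gamma)| = \phi(F)$. Then $\gamma^{-1}\tau = \tau_j$ for some $j$, and
\[ \phi(F) \leq |f(\gamma\gamma_j')| + |f(\gamma\gamma_j'')| + |\langle \gamma \, \delta b_j, c \rangle| \leq \phi(F') + \phi(F'') + \epsilon(\tau). \qedhere \]
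\end{proof}

Define the \emph{weight} of a block to be the sum of $\epsilon(\tau)$ over its triangles. By Lemma~\ref{lem:transfer}(ii), the weights of all blocks sum to at most $Cm$.

\begin{lem} \label{lem:weight}
If a frame $F$ belongs to a block then $\phi(F)$ is at most the weight of that block.
\end{lem}

\begin{proof}
The dual graph of the Farey tessellation is a tree. Choose one side of the edge $F$, and apply Lemma~\ref{lem:transfer}(iii) to the triangle adjacent to $F$ on that side. Then apply it to the triangles beyond the other two edges of this triangle, and continue outwards. No triangle is used twice. After $t$ steps, $\phi(F)$ is bounded by the weight of the block plus the sum of $\phi$ over the $2^t$ edges reached at step $t$. The latter sum vanishes for large $t$, since $\phi$ has finite support.
\end{proof}

For each integer $j \geq 1$ let $\mc{F}_j = \{F : \phi(F) \geq j\}$. By Lemma~\ref{lem:weight}, every block which meets $\mc{F}_j$ has weight at least $j$, so there are at most $Cm/j$ such blocks. Lemma~\ref{lem:frames} therefore gives
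\[ \sum_F \phi(F) = \sum_{j \geq 1} |\mc{F}_j| \leq C \sum_{j \geq 1} \left( \frac{m}{j} \right)^{Q/(Q-1)} \leq C m^{Q/(Q-1)}. \]
Together with Lemma~\ref{lem:transfer}(i), this proves \eqref{eq:top} and hence the upper bound in Theorem~\ref{thm2}.

\section{Cycles with Large Filling Volume}

We obtain both lower bounds by integrating a closed differential form which is bounded on the thick part. This is the method used in \cite[Chapter~10]{ECHLPT} in dimension $n-1$. Let $\Gamma = \SL_n(\Z)$, let $X = \SL_n(\R)/\SO(n)$ with base point $o$, and let $X_0$ and $\rho$ be as in Section~\ref{sec:thm1}.

Fix block sizes $n_1 + \cdots + n_s = n$. Let $M \leq \SL_n(\R)$ be the block diagonal subgroup and let $N$ be the block unitriangular subgroup. Put $k = \dim N$ and assume that $k \geq 2$. Every point of $X$ has the form $ugo$ with $g \in M$ and a unique $u \in N$. Write $\pi : X \rightarrow N$ for the map $ugo \mapsto u$, and let $\omega$ be the pull-back under $\pi$ of a Haar volume form on $N$.

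\begin{lem} \label{lem:form}
The form $\omega$ is bounded on every bounded neighbourhood of $X_0$.
\end{lem}

\begin{proof}
The isometry $ug$ pulls $\omega$ back to $\det(\Ad g|_{\mathfrak{n}}) \, \omega$, where $\mathfrak{n}$ is the Lie algebra of $N$. So the norm of $\omega$ at $ugo$ is a constant multiple of $|\det(\Ad g|_{\mathfrak{n}})|$. Let $d_i$ be the absolute value of the determinant of the $i$-th block of $g$, and put $D_i = d_1 \cdots d_i$. Since $D_s = 1$,
\[ |\det(\Ad g|_{\mathfrak{n}})| = \prod_{i<j} d_i^{n_j} d_j^{-n_i} = \prod_{i=1}^{s-1} D_i^{n_i + n_{i+1}}. \]
Let $w_i$ be the exterior product of the first $n_1 + \cdots + n_i$ standard basis vectors, so that $D_i^{-1} = |(ug)^{-1} w_i|$. If $ugo$ lies in a given bounded neighbourhood of $X_0$ then $ug = \gamma h$, with $\gamma \in \Gamma$ and $h$ in a fixed compact set. The vector $\gamma^{-1}w_i$ is non-zero and integral, so $|h^{-1}\gamma^{-1}w_i|$ is bounded away from zero. Hence each $D_i$ is bounded above.
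\end{proof}

\begin{lem} \label{lem:lower}
Let $H \leq NM$ be a closed connected subgroup in which $H \cap \Gamma$ is cocompact, and give $H$ a left-invariant Riemannian metric. Let $z$ be a $(k-1)$-cycle in $H$ whose projection to $N$ is the oriented boundary of a compact domain $\Omega$. Then
\[ \FV^k_{X_0}(C \mass z) \geq C^{-1} \vol \Omega - C \mass z. \]
\end{lem}

\begin{proof}
The orbit map $H \rightarrow X$ is Lipschitz, and its image lies in a bounded neighbourhood of $X_0$. On this neighbourhood $\rho$ is Lipschitz and moves points a bounded distance. Let $z_1$ be the image of $z$ in $X$ and put $z_0 = \rho_\# z_1$, so that $\mass z_0 \leq C \mass z$. The geodesic homotopy from $z_0$ to $z_1$ gives a chain $b$ with $\partial b = z_1 - z_0$. It has mass at most $C \mass z$ and lies in a bounded neighbourhood of $X_0$.

If $c$ fills $z_0$ in $X_0$ then $\pi_\#(c+b)$ has boundary $\partial\Omega$. The volume form on $N$ is exact, so Stokes' theorem and Lemma~\ref{lem:form} give
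\[ \vol \Omega = \int_{c+b} \omega \leq C (\mass c + \mass b). \qedhere \]
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm2}]
Take all the $n_i$ equal to $1$, so that $k = \nu$, and take $H = N$. Use the left-invariant metric in which the matrix units form an orthonormal basis of $\mathfrak{n}$. For $\lambda \geq 1$, let $\Delta_\lambda$ be the automorphism of $N$ which multiplies the $(i,j)$ entry by $\lambda^{j-i}$. It multiplies $\nu$-dimensional volume by $\lambda^Q$. Every exponent $j-i$ is at least $1$, so it multiplies $(\nu-1)$-dimensional volume by at most $\lambda^{Q-1}$.

Let $\Omega$ be the image under $\Delta_\lambda$ of a fixed smooth ball, and let $z = \partial\Omega$. Lemma~\ref{lem:lower} gives
\[ \FV^\nu_{X_0}(C\lambda^{Q-1}) \geq C^{-1}\lambda^Q - C\lambda^{Q-1} \]
for all $\lambda \geq 1$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
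Take two blocks, of sizes $a$ and $b = n-a$, so that $k = ab$. Identify $\Z^b$ with the ring of integers of a totally real number field of degree $b$. By Dirichlet's unit theorem, the totally positive units form a cocompact lattice in a diagonalisable subgroup $A \cong \R^{b-1}$ of $\SL_b(\R)$. Place $A$ in the second block of $M$ and let $H = NA$. Then $H \cap \Gamma$ is cocompact in $H$.

Under $A$ the group $N$ splits into $b$ eigenspaces of dimension $a$. Thus $H$ has coordinates $(x_i, y_i) \in \R^a \times (0,\infty)$, for $1 \leq i \leq b$, subject to $\prod y_i = 1$. In these coordinates the projection to $N$ is given by $(x_1, \ldots, x_b)$, and
\[ \sum_{i=1}^b \frac{|dx_i|^2 + dy_i^2}{y_i^2} \]
is a left-invariant metric. In other words, $H$ is a horosphere in a product of $b$ hyperbolic spaces of dimension $a+1$.

For $\lambda \geq 2$, let $z$ be the intersection of $H$ with the product of the hemispheres $|x_i|^2 + y_i^2 = \lambda^2$. This is a sphere of dimension $ab-1$. It projects homeomorphically onto the boundary of
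\[ \Omega = \Big\{ x \, : \, |x_i| < \lambda \text{ for all $i$, and } \prod_i (\lambda^2 - |x_i|^2) \geq 1 \Big\}. \]
The domain $\Omega$ contains every $x$ with all $|x_i| \leq \lambda/2$, so $\vol\Omega \geq C^{-1}\lambda^{ab}$.

Each hemisphere is a hyperbolic space of dimension $a$. A point of it at distance $t_i$ from the top has $y_i = \lambda/\cosh t_i$. Using polar coordinates in each hemisphere, we see that the volume of $z$ is a constant multiple of the integral of $\prod_i \sinh^{a-1} t_i$ over the hypersurface
\[ \Big\{ t \in [0,\infty)^b \, : \, \sum_i \log\cosh t_i = b \log\lambda \Big\}. \]
On this hypersurface the integrand is at most $\lambda^{b(a-1)}$. The hypersurface is part of the boundary of a convex set of diameter at most $C\log\lambda$, so its area is at most $C(\log\lambda)^{b-1}$. Hence
\[ \mass z \leq C\lambda^{b(a-1)}(\log\lambda)^{b-1}. \]
By Lemma~\ref{lem:lower}, for all large $\lambda$ we have
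\[ \FV^{ab}_{X_0}\big(C\lambda^{b(a-1)}(\log\lambda)^{b-1}\big) \geq C^{-1}\lambda^{ab}. \]
It follows that $\FV^{ab}_\Gamma(m) \succeq m^p$ for every $p < a/(a-1)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABDY} A. Abrams, N. Brady, P. Dani and R. Young, \emph{Homological and homotopical Dehn functions are different}, Proc. Natl. Acad. Sci. USA 110 (2013).

\bibitem{Ash} A. Ash, \emph{Small-dimensional classifying spaces for arithmetic subgroups of general linear groups}, Duke Math. J. 51 (1984).

\bibitem{AR} A. Ash and L. Rudolph, \emph{The modular symbol and continued fractions in higher dimensions}, Invent. Math. 55 (1979).

\bibitem{Borel} A. Borel, \emph{Compact Clifford--Klein forms of symmetric spaces}, Topology 2 (1963).

\bibitem{BS} A. Borel and J.-P. Serre, \emph{Corners and arithmetic groups}, Comment. Math. Helv. 48 (1973).

\bibitem{BV} M. R. Bridson and K. Vogtmann, \emph{Automorphism groups of free groups, surface groups and free abelian groups}, in Problems on mapping class groups and related topics, Proc. Sympos. Pure Math. 74, Amer. Math. Soc., 2006.

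\bibitem{Dison} W. Dison, \emph{An isoperimetric function for Bestvina-Brady groups}, Bull. Lond. Math. Soc. 40 (2008).

\bibitem{ECHLPT} D. B. A. Epstein, J. W. Cannon, D. F. Holt, S. V. F. Levy, M. S. Paterson and W. P. Thurston, \emph{Word processing in groups}, Jones and Bartlett, 1992.

\bibitem{FOP} K. F\"assler, T. Orponen and A. Pinamonti, \emph{Planar incidences and geometric inequalities in the Heisenberg group}, preprint, 2020.

\bibitem{GS} S. M. Gersten and H. Short, \emph{Some isoperimetric inequalities for kernels of free extensions}, Geom. Dedicata 92 (2002).

\bibitem{Gro83} M. Gromov, \emph{Filling Riemannian manifolds}, J. Differential Geom. 18 (1983).

\bibitem{Gro93} M. Gromov, \emph{Asymptotic invariants of infinite groups}, London Math. Soc. Lecture Note Ser. 182, Cambridge Univ. Press, 1993.

\bibitem{GK} L. Guth and N. H. Katz, \emph{On the Erd\H{o}s distinct distances problem in the plane}, Ann. of Math. 181 (2015).

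\bibitem{Isl} H. Isleifsson, \emph{Linear isoperimetric inequality for homogeneous Hadamard manifolds}, J. Topol. Anal.

\bibitem{KMS} H. Kaplan, J. Matou\v{s}ek and M. Sharir, \emph{Simple proofs of classical theorems in discrete geometry via the Guth--Katz polynomial partitioning technique}, Discrete Comput. Geom. 48 (2012).

\bibitem{Leu95} E. Leuzinger, \emph{An exhaustion of locally symmetric spaces by compact submanifolds with corners}, Invent. Math. 121 (1995).

\bibitem{Leu04} E. Leuzinger, \emph{On polyhedral retracts and compactifications of locally symmetric spaces}, Differential Geom. Appl. 20 (2004).

\bibitem{Leu14} E. Leuzinger, \emph{Optimal higher-dimensional Dehn functions for some CAT(0) lattices}, Groups Geom. Dyn. 8 (2014).

\bibitem{LP} E. Leuzinger and C. Pittet, \emph{Isoperimetric inequalities for lattices in semisimple Lie groups of rank 2}, Geom. Funct. Anal. 6 (1996).

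\bibitem{LY} E. Leuzinger and R. Young, \emph{Filling functions of arithmetic groups}, Ann. of Math. 193 (2021); arXiv:1710.00732.

\bibitem{ST} E. Szemer\'edi and W. T. Trotter, \emph{Extremal problems in discrete geometry}, Combinatorica 3 (1983).

\bibitem{Wenger} S. Wenger, \emph{A short proof of Gromov's filling inequality}, Proc. Amer. Math. Soc. 136 (2008).

\bibitem{Young} R. Young, \emph{Homological and homotopical higher-order filling functions}, Groups Geom. Dyn. 5 (2011).

\end{thebibliography}

\end{document}
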